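\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\bT{{\mathbf T}}
\def\bP{{\mathbf P}}
\def\eps{\varepsilon}
\def\tr{\operatorname{tr}}
\def\Ad{\operatorname{Ad}}
\def\Ham{\operatorname{Ham}}

\title{Spectral Gap for Quantized Stochastic Flows.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Berezin--Toeplitz quantization of a Hamiltonian stochastic
flow on a compact K\"ahler manifold. We show that the resulting diffusion
on the projective unitary group has a spectral gap in all representations
at once. The gap is bounded below independently of $\hbar$ if the noise has
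a power law spectrum, and by ${\rm const}/|\log\hbar|$ under a bracket
condition. It follows that for almost every realization of the noise an
arbitrary initial state evolves into a Gaussian random wave. The proof rests
on an energy estimate for the quantum two--point motion.
\end{abstract}
\maketitle

\section{Introduction.}

This paper concerns the long time evolution of a quantum system whose
classical limit is chaotic. According to Berry \cite{Be}, Berry \& Balazs
\cite{BB}, and Bohigas, Giannoni \& Schmit \cite{BGS}, the wave functions
of such a system should look locally like Gaussian random waves, and its
spectrum like that of a random matrix. For compact phase spaces see
Nonnenmacher \& Voros \cite{NV}.

Classical mechanics describes the quantum evolution only up to times of
order $|\log\hbar|$, and the conjectures concern interference, which it does
not see. Here we consider Hamiltonians which are white noise in time,
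regular in space, and independent of $\hbar$. The classical system is then
a stochastic flow. The propagator is a diffusion on a unitary group whose
dimension grows as $\hbar\to 0$. For fixed $\hbar$ a controllable diffusion
of this kind converges to the Haar measure, see Banchi, Burgarth \&
Kastoryano \cite{BBK}. The problem is to bound the rate as $\hbar\to0$,
when the noise acts appreciably in only a vanishing proportion of the
directions of the group.

We prove that {\it nondegeneracy of the classical flow forces the
propagator to approach the Haar measure at a rate which is uniform in
$\hbar$, up to at most one logarithm}. This has the following consequences:
\begin{itemize}
\item The moments of the propagator of all orders converge at a common
exponential rate.
\item For almost every realization of the noise, any initial state is
locally Gaussian at times much longer than $|\log\hbar|$.
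\item After a time polynomial in $1/\hbar$ the eigenvalue spacings are
those of the circular unitary ensemble.
\end{itemize}

As an example, take $N$ bosons in a fixed number of modes, so that
$\hbar=1/N$. Let the one--body fields and the strength of one mean field
interaction fluctuate. The number of noise sources does not depend on $N$.
Still, for every $t$, the first $t$ moments of the propagator are close to
those of a Haar unitary after time $O(t\log^2N)$. Random bosonic circuits of
a similar kind were studied numerically in \cite{OA}.

Equidistribution of evolved states was proved by Schubert \cite{Sc} and
Eswarathasan \& Rivi\`ere \cite{ER}. The closest results on Gaussian limits
are due to Ingremeau \& Rivera \cite{IR} and Ingremeau \& Vogel \cite{IV},
who treat Lagrangian states on negatively curved manifolds. In \cite{IR} the
initial phase is generic, and $\hbar\to0$ before the time tends to infinity.
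In \cite{IV} there is a static random perturbation whose correlation length
shrinks with $\hbar$, and almost sure convergence holds along sparse
sequences. Quantitative gaps for moment operators are known for circuits
and Brownian Hamiltonians on qubits \cite{BHH,OB,CH}, and uniformly gapped
generating sets of $SU(d)$ have recently been built from qubit gates
\cite{AB}. These works rely on a tensor product structure, which is absent
here. Our argument needs randomness in time, so it leaves the conjectures
for deterministic Hamiltonians open.

Several tools are borrowed. The control of the two--point motion by a
negative power of the distance is due to Baxendale \& Stroock \cite{BS} and
Dolgopyat, Kaloshin \& Koralov \cite{DKK}. From \cite{DKK} we also take the
passage from multipoint moments to almost sure statements. Our use of
invariant measures on directions goes back to Furstenberg \cite{F}, the use
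of invariant states to Bekka \cite{Bk} and Popa \cite{Po}, and the weighted
eigenvector estimate to Agmon \cite{Ag}.

The results are stated in Section \ref{results}. Section \ref{two} treats
the two--point motion, Section \ref{multi} the moments of a fixed order, and
Section \ref{all} arbitrary representations. The consequences are derived
in Section \ref{conseq}.

\section{Spectral Gap Theorems and an application to bosons.}
\label{results}

\subsection{Quantized Stochastic Flows}

Let $M$ be a compact connected K\"ahler manifold of complex dimension $n$,
whose K\"ahler form is given by the curvature of a Hermitian holomorphic
line bundle $L$. Denote by $d$ the distance and by $\mu$ the volume,
normalized by $\mu(M)=1$. For $N=1/\hbar$ let $H=H_N$ be the space of
holomorphic sections of $L^N$, with the $L^2(\mu)$ norm. Its dimension $D$
is of order $N^n$. Let $\Pi$ be the orthogonal projection onto $H$, and let
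$T_f=\Pi f\Pi$ be the Toeplitz operator of a function $f$. Then
$\|T_f\|\le\sup|f|$, and $T_f\ge0$ if $f\ge0$. Throughout, $N$ is large and
constants do not depend on $N$. We use three standard facts.

(Q1) ({\it correspondence principle} \cite{BMS,MM,CP}) There is an integer
$k$ such that
\[
\|T_fT_h-T_{fh}\|+\|iN[T_f,T_h]-T_{\{f,h\}}\|\le
CN^{-1}\|f\|_{C^k}\|h\|_{C^k}.
\]
This fixes the normalization of the Poisson bracket. For real smooth $u$ we
have $T_{u^2}-T_u^2=c_0N^{-1}T_{|du|^2}+O(N^{-2})$ with a constant $c_0$.
We choose $k$ so that (Q1) also holds on $M\times\overline M$.

(Q2) ({\it scaling limit} \cite{BSZ,MM}) Near each $y\in M$ choose,
measurably and with uniform bounds, holomorphic coordinates $z$ centered and
isometric at $y$, and a holomorphic frame of $L$ of squared norm
$\exp(-|z|^2+O(|z|^3))$. For $\psi\in H$ let $\psi_y(z)$ be the coefficient
of $\psi$ in the induced frame at the point $z/\sqrt N$. In these variables
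$D\mu\to\pi^{-n}dz$, and the kernel $D^{-1}\Pi$ tends to
$e^{z\cdot\bar z'}$, locally uniformly and uniformly in $y$. In particular,
$\Pi(y,y)/D\to1$.

Let $G$ be the set of finite words in the Hamiltonian flows of the functions
$f_a$, $a\ge1$, introduced below. A word $g$ defines a diffeomorphism, also
denoted by $g$. It defines a unitary operator $U_g$ as well, in which the
time $s$ map of $f_a$ is replaced by $\exp(-isNT_{f_a})$. Integrating (Q1)
we get, for smooth $h$,
\begin{equation}\label{egorov}
U_g^*T_hU_g=T_{h\circ g}+O(N^{-1}).
\end{equation}

(Q3) ({\it localization} \cite{Z,CL}) For each $g\in G$ and $j$ the kernel
of $U_g$ satisfies
\[
|U_g(x,y)|\le C_{g,j}\,N^n\big(1+\sqrt N\,d(x,gy)\big)^{-j}.
\]
For the empty word this is a bound on $\Pi(x,y)$.

Let $f_0,f_1,f_2,\dots$ be a finite or infinite sequence of real $C^\infty$
functions on $M$, and let $W_a$ be independent Brownian motions. The
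propagator $U_s=U_s^{(N)}$ is the solution of
\begin{equation}\label{SDE}
dU_s=-iNT_{f_0}U_s\,ds-iN\sum_{a\ge1}T_{f_a}U_s\circ dW_a(s),\qquad U_0=1.
\end{equation}
The same Brownian motions are used for all $N$. No condition is placed on
$f_0$. The following two assumptions are always in force.

(A) ({\it regularity}) $\sum_{a\ge1}\|f_a\|^2_{C^{k+2}}<\infty$.

(B) ({\it bracket condition}) The Lie algebra generated under the Poisson
bracket by the constants and the $f_a$, $a\ge1$, is dense in $C^\infty(M)$.

The third assumption is made only where indicated.

(C) ({\it power law spectrum}) There are $\ell$ and $C$ such that every real
$u\in C^\infty(M)$ can be written as $u={\rm const}+\sum_{a\ge1}c_af_a$ with
$\sum c_a^2\le C\|u\|^2_{C^\ell}$.

All three hold on any $M$ if $f_a=\lambda_a^{-\sigma}e_a$, where $e_a$ are
the normalized nonconstant Laplace eigenfunctions, $\lambda_a$ are their
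eigenvalues, and $\sigma$ is large. In this way the noise can have any
prescribed finite smoothness.

\subsection{The Spectral Gap}

Let $\rho_t(U)=U^{\otimes t}\otimes\bar U^{\otimes t}$, and let $dU$ be the
Haar measure. We begin with the moments of a fixed order.

\begin{theorem}\label{fixed}
There is $\gamma>0$ such that for each $t$, all $N\ge N_0(t)$, and all
$s\ge0$
\[
\Big\|\E\rho_t(U_s)-\int\rho_t(U)\,dU\Big\|\le e^{-\gamma s}.
\]
\end{theorem}

Our main result removes the restriction on the order. Since phases have no
physical meaning, we state it for the projective unitary group $PU(H)$.

\begin{theorem}\label{main}
There are $c>0$ and $N_0$ such that for $N\ge N_0$ and every unitary
representation $\rho$ of $PU(H_N)$ without nonzero invariant vectors
\[
\|\E\rho(U_s)\|\le e^{-\gamma_Ns},\qquad s\ge 0,
\]
where $\gamma_N=c/\log N$. If (C) holds, one can take $\gamma_N=c$.
\end{theorem}

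In particular, this bounds the gap of (\ref{SDE}) on $L^2(PU(H_N))$. The
expectation of any monomial of bidegree $(t,t)$ in the entries of $U_s$ is
within $e^{-\gamma_Ns}$ of its Haar value. There are at most $D^{4t}$ such
monomials. So for every $t$ the law of $U_s$ is an approximate unitary
$t$-design once $s\ge Ct\log N/\gamma_N$.

\begin{remark}
A constant rate is the best possible. Indeed, let $f_0=0$. By (Q1), the
traceless part of $T_u$, for a fixed nonconstant $u$, has bounded Rayleigh
quotient for the form (\ref{form}) below in the adjoint representation. We
do not know whether the logarithm can be removed under (A) and (B) alone.
\end{remark}

\subsection{Random Waves and Random Matrices}

The random wave in this setting is the Bargmann--Fock field. It is the
circularly symmetric Gaussian entire function on $\C^n$ with covariance
$e^{z\cdot\bar z'}$. For $\psi\in H$, the {\it local law} of $\psi$ is the
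law of the function $e^{i\theta}\psi_y$, where $y$ has distribution $\mu$
and $\theta$ is an independent uniform phase.

\begin{theorem}\label{wave}
Let $\psi^N\in H_N$ be arbitrary nonrandom unit vectors, and let
$s_N/\log N\to\infty$. Then almost surely the local law of $U_{s_N}\psi^N$
converges weakly, for the topology of locally uniform convergence, to the
law of the Bargmann--Fock field.
\end{theorem}

\begin{theorem}\label{CUE}
For each $j$ there is $C$ such that for $s\ge CD^2\log N/\gamma_N$ the
propagator can be coupled with a Haar distributed unitary $V$ so that
\[
\E\min_\theta\|e^{i\theta}U_s-V\|\le N^{-j}.
\]
\end{theorem}

By the Hoffman--Wielandt inequality the two spectra then agree, up to a
rotation, with an error far below the mean spacing.

\subsection{Application to bosons.}

Let $M=\C P^n$. Then $H_N$ is the space of $N$ bosons in $n+1$ modes, and
for $n=1$ it is a spin $N/2$. The Toeplitz operators of the functions
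$z_i\bar z_j/|z|^2$ span the one--body operators. That of $|z_0|^4/|z|^4$ is
a quadratic polynomial in the occupation number of one mode.

{\bf Theorem 2$'$.} {\it Let the $f_a$, $a\ge1$, be the real and imaginary
parts of the $z_i\bar z_j/|z|^2$ and the function $|z_0|^4/|z|^4$, with
arbitrary nonzero amplitudes. Then Theorems \ref{fixed}--\ref{CUE} hold with
$\gamma_N=c/\log N$.}

{\it Proof:} We verify (B). The complex Laplace eigenspaces
$\mathcal H_l$, $l\ge0$, are inequivalent irreducible representations of
$SU(n+1)$, and $\mathcal H_l$ contains $\phi^l$, where
$\phi=z_0\bar z_1/|z|^2$. The complexified Lie algebra contains
$\mathcal H_0\oplus\mathcal H_1$, so it is $SU(n+1)$-invariant. Because of
the quartic function it contains $\mathcal H_2$. Hence it contains $\phi h$,
where $h=|z_0|^2/|z|^2$. Since $\{h,\phi\}$ is a nonzero multiple of $\phi$,
the bracket $\{\phi h,\phi^l\}$ is a nonzero multiple of $\phi^{l+1}$ for
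$l\ge1$. Thus the algebra contains every $\mathcal H_l$. Q.E.D.

\section{The quantum two--point motion.}\label{two}

\subsection{Outline of the proof}

Let $\rho$ be a finite dimensional unitary representation of $U(H)$. Define
the linear map $\dot\rho$ by $\rho(e^{isA})=e^{is\dot\rho(A)}$ for Hermitian
$A$. Put $X_a=-iN\dot\rho(T_{f_a})$ and
\begin{equation}\label{form}
\cL=-\sum_{a\ge1}X_a^2,\qquad
\cE(v)=\langle\cL v,v\rangle=\sum_{a\ge1}\|X_av\|^2 .
\end{equation}
By Ito's formula $\E\rho(U_s)=\exp\big(s(X_0-\frac12\cL)\big)$, and $X_0$ is
skew-adjoint. So if $\cL\ge\lambda$ on a subrepresentation, then
$\|\E\rho(U_s)\|\le e^{-\lambda s/2}$ there. Theorems \ref{fixed} and
\ref{main} are thus reduced to lower bounds for $\cL$, and in their proofs
we set $f_0=0$.

Think of a vector of $\rho_t$ as a state of $t$ positive and $t$ negative
charges on $M$. The factor $N$ in $X_a$ forces a state of bounded energy to
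be locally neutral. In this section we show that, at low energy, two
opposite charges are rarely close unless they form the invariant vector of
$H\otimes\bar H$. These two facts give Theorem \ref{fixed}. Its cases
$t\le4$ show that in any representation the charge fluctuations reach their
equilibrium size in time $O(\log N)$, and this gives Theorem \ref{main}.

Identify $\cP=H\otimes\bar H$ with the operators on $H$, or with their
kernels $w(x,y)$, under the Hilbert--Schmidt norm. The group acts by
conjugation, denoted by $\Ad$. Let $\cP_0$ be the traceless part. Let $\bP$
be the orthogonal projection of the $L^2$ kernels onto $\cP$, and put
$\bT_F=\bP F\bP$ for a function $F$ on $M\times M$. These are the Toeplitz
operators of $M\times\overline M$. For a function $h$ on $M$ put
\[
Z_hw=[T_h,w]=\bT_{h(x)-h(y)}w .
\]
Fix an isometric embedding $u=(u_1,\dots,u_m)$ of $M$ into $\R^m$. After a
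generic rotation all the $u_l$ are Morse functions. The squared distance
between the two points is represented by
\begin{equation}\label{Delta}
\Delta=\sum_lZ_{u_l}^2=\bT_{|u(x)-u(y)|^2}+O(N^{-1}).
\end{equation}
The operators $Z_h$ and $\Delta$ preserve $\cP_0$. The remaining particles
are described by an arbitrary finite dimensional unitary representation
$\sigma$ of $U(H)$ on a space $K$. We view elements of $\cP\otimes K$ as
$K$-valued kernels.

\begin{proposition}\label{hardy}
There is $C_1$ such that for all large $N$, all $K$, and all
$w\in\cP_0\otimes K$
\[
\|w\|^2\le C_1\big(\cE(w)+\langle\Delta w,w\rangle\big).
\]
\end{proposition}

\subsection{Preparatory Lemmas and the proof}

Let $SM$ be the bundle of tangent rays, and $\Ham$ the group of Hamiltonian
diffeomorphisms.

\begin{lemma}\label{classical}
(a) The only $G$-invariant probability measure on $M$ is $\mu$, and the
$G$-invariant elements of $L^2(M\times M)$ are constants.

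(b) There is no $G$-invariant probability measure on $SM$.

(c) For each Morse function $h$ and $\eps>0$ there is $g\in G$ such that
$\mu\{|d(h\circ g)|\ge\eps\}<\eps$.
\end{lemma}

{\it Proof:} By the product and commutator formulas for flows, the
Hamiltonians whose flows lie in the $C^1$ closure of $G$ form a closed Lie
subalgebra of $C^\infty(M)$. By (B), this closure contains $\Ham$. So it
suffices to prove the Lemma for $\Ham$.

The fields induced by Hamiltonian vector fields span the tangent spaces of
the connected manifolds $M$, $SM$, and $\{(x,y):x\ne y\}$. This proves (a).
It also shows that an invariant measure on $SM$ would have a smooth positive
density. But take an element of $\Ham$ which is locally
$(\xi,\eta)\mapsto(2\xi,\eta/2)$ in Darboux coordinates. It has a fixed point
in $SM$ with Jacobian $2^{-2n}$. This proves (b).

For (c), cover $M$ up to a set of small measure by finitely many disjoint
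Darboux cubes, in each of which $h=\xi_1+{\rm const}$. Rescale such a cube to
unit size and consider the baker's map
\[
(\xi_1,\eta_1)\mapsto\big((\xi_1+j)/q,\ q\eta_1-j\big),\qquad
j/q<\eta_1<(j+1)/q .
\]
Its restriction to $q$ slightly smaller closed strips extends to a compactly
supported area-preserving diffeomorphism of the open square \cite{Mo}, which
is Hamiltonian by \cite{Sm}. Multiply the time dependent Hamiltonian by a
cutoff in the other variables, equal to one on most of their range. Do this
in all the cubes. The resulting $g\in\Ham$ satisfies
$d(h\circ g)=q^{-1}dh$ outside a set of small measure. It remains to take
$q$ large. Q.E.D.

\begin{lemma}\label{state}
Let $K_j$ be Hilbert spaces, and let $b_j\in L^2(M;K_j)$ be unit vectors.
Suppose that for each $g\in G$ there are unitary operators $\sigma_j(g)$ on
$K_j$ with $\|b_j\circ g-\sigma_j(g)b_j\|\to0$. Then $\int b_j\,d\mu$ does
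not tend to zero.
\end{lemma}

{\it Proof:} Suppose it does. A generalized limit
$\omega(S)=\lim\langle(S\otimes1)b_j,b_j\rangle$ is a state on the bounded
operators on $L^2(M)$, invariant under conjugation by $G$. On compact
operators it is given by a trace class operator commuting with $G$. By Lemma
\ref{classical}(a) the kernel of this operator is constant. The constant is
zero because $\int b_j\,d\mu\to0$. So $\omega$ vanishes on compact operators.
On pseudodifferential operators of order zero it is therefore the integral
of the principal symbol against an invariant probability measure on $S^*M$.
The symplectic form identifies $S^*M$ with $SM$, and we get a contradiction
with Lemma \ref{classical}(b). Q.E.D.

Let $P_y$ be the orthogonal projection of $H$ onto the line of the coherent
state $\Pi(\cdot,y)$.

\begin{lemma}\label{fock}
Uniformly in $y$ we have $NT_{|u-u(y)|^2}\ge n+(1-P_y)-o(1)$.
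\end{lemma}

{\it Proof:} It is enough to test the inequality along a sequence of points
$y$ and unit vectors $\psi$ for which $N\int|u-u(y)|^2|\psi|^2d\mu$ is
bounded. By (Q2) and Montel's theorem, along a subsequence
$D^{-1/2}\psi_y$ converges locally uniformly to an entire function
$F=\sum c_\alpha z^\alpha/\sqrt{\alpha!}$. The bound on the second moment
prevents loss of mass, so $\sum|c_\alpha|^2=1$. Moreover,
$\|P_y\psi\|^2=|\psi(y)|^2/\Pi(y,y)\to|c_0|^2$. By Fatou's lemma the lower
limit of the second moments is at least
\[
\pi^{-n}\int|z|^2|F|^2e^{-|z|^2}dz=\sum(n+|\alpha|)|c_\alpha|^2
\ge n+1-|c_0|^2 .
\]
Q.E.D.

{\it Proof of Proposition \ref{hardy}:} Assume the contrary. Then along a
sequence $N\to\infty$ there are unit vectors $w\in\cP_0\otimes K$ with
$\cE(w)\to0$ and $\langle\Delta w,w\rangle\to0$. We write $w\approx w'$ if
$\|w-w'\|\to0$. Since $\|e^{sX_a}w-w\|\le|s|\,\|X_aw\|$, for each $g\in G$
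\begin{equation}\label{inv}
\big(\Ad U_g\otimes\sigma(U_g)\big)w\approx w .
\end{equation}
Let $\nu$ be the probability measure $|w(x,y)|^2d\mu(x)d\mu(y)$. By
(\ref{Delta}) it concentrates on the diagonal.

Let $g$ act diagonally on $M\times M$, and let $F$ be a Lipschitz function.
The kernel of $F\Ad U_g-\Ad U_g\,(F\circ g)$ is
\[
\big(F(x,y)-F(gx',gy')\big)\,U_g(x,x')\,\overline{U_g(y,y')} .
\]
By (Q3) and the Schur test this operator has norm at most
$C_g{\rm Lip}(F)/\sqrt N$. Together with (\ref{inv}) this gives, uniformly
over $|F|\le1$,
\begin{equation}\label{transport}
|\nu(F)-\nu(F\circ g)|\le C_g{\rm Lip}(F)/\sqrt N+o(1).
\end{equation}
In particular, by Lemma \ref{classical}(a), the first marginal of $\nu$
tends to $\mu$.

{\it Step 1. The variable $\sqrt Nd(x,y)$ is tight under $\nu$.} For nearby
$x\neq y$ let $e(x,y)\in S_xM$ be the direction from $x$ to $y$. Along a
subsequence the law of $(\sqrt Nd,e)$ converges on $[0,\infty]\times SM$.
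Let $\nu_\infty$ be the part of the limit on $\{\infty\}\times SM$. Take
$\varphi\in C^\infty(SM)$, and a smooth $\vartheta$ equal to $0$ on $[0,1]$
and to $1$ on $[2,\infty]$. Apply (\ref{transport}) to
$F=\vartheta(\sqrt Nd/R)\varphi(e)$, cut off outside a fixed neighborhood of
the diagonal. Here ${\rm Lip}(F)\le C\sqrt N/R+C$. The ratio
$d(gx,gy)/d(x,y)$ is bounded above and below, and $e(gx,gy)$ is within
$O(d(x,y))$ of $g_*e(x,y)$. Letting $N\to\infty$ and then $R\to\infty$, we
get $\nu_\infty(\varphi)=\nu_\infty(\varphi\circ g_*)$. By Lemma
\ref{classical}(b), $\nu_\infty=0$. Thus
$\delta(R)=\limsup\nu\{\sqrt Nd>R\}$ tends to zero as $R\to\infty$.

{\it Step 2. Put $Y_l=\sqrt NZ_{u_l}$. Then $e^{isY_l}w\approx w$ for each
$s$.} Take $g$ from Lemma \ref{classical}(c) for the function $u_l$. Let
$h=u_l\circ g$ and
\[
\Omega=\{(x',y'):\ |dh(x')|<\eps,\ \sqrt Nd(x',y')\le R\}.
\]
Then $\limsup\nu(\Omega^c)\le\eps+\delta(R)$. For $(x',y')\in\Omega$ we have
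$|h(x)-h(y)|\le\eps\beta+C_h\beta^2$, where
$\beta=d(x,x')+d(x',y')+d(y',y)$. By (Q3) and the Schur test, the vector
$w'=\bP(1_\Omega w)$ satisfies
\[
\|\sqrt NZ_hw'\|\le C\eps(R+1)+o(1),\qquad \|w-w'\|^2\le\nu(\Omega^c),
\]
with $C$ independent of $g$. By (\ref{egorov}), conjugation by $\Ad U_g$
takes $Y_l$ to $\sqrt NZ_h+O(N^{-1/2})$. Using (\ref{inv}) we obtain
\[
\limsup\|e^{isY_l}w-w\|\le2(\eps+\delta(R))^{1/2}+C|s|\eps(R+1).
\]
Now let $\eps\to0$ and then $R\to\infty$.

{\it Step 3. We may assume that $N\langle\Delta w,w\rangle\to0$.} Fix
$\eps>0$ and let $\Psi_l=\exp(-Y_l^2/\eps^2)$. This is a Gaussian average of
the $e^{isY_l}$, so $\Psi_lw\approx w$. By (Q1),
$[Y_j,Y_l]=-iZ_{\{u_j,u_l\}}+O(N^{-1})$. This operator is bounded, and its
value on $w$ tends to zero since $\nu$ concentrates on the diagonal. By
Step 2 and the formula
\[
[Y_j,e^{isY_l}]=i\int_0^se^{i(s-s')Y_l}[Y_j,Y_l]e^{is'Y_l}ds',
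\]
the operator $[Y_j,\Psi_l]$ has the same two properties. Since
$\|Y_j\Psi_j\|\le\eps$, the vector $w'=\Psi_1\cdots\Psi_mw\in\cP_0\otimes K$
satisfies $w'\approx w$ and $\limsup\|Y_jw'\|\le\eps$ for all $j$. Let
$\eps\to0$ slowly and replace $w$ by $w'/\|w'\|$. Relation (\ref{inv})
persists, and the energy will not be used again.

{\it Step 4. The operator $w$ is close to a multiplication operator.} On the
space of all $L^2$ sections we have the orthogonal decomposition
\[
[u_l,w]=[T_{u_l},w]+(1-\Pi)u_lw-wu_l(1-\Pi).
\]
As the embedding is isometric, $\sum|du_l|^2$ is constant. So by (Q1) the
operator $N\sum_l\Pi u_l(1-\Pi)u_l\Pi$ on $H$ is a constant plus
$O(N^{-1})$. Hence, with a constant $\kappa$ independent of $w$,
\[
N\int|u(x)-u(y)|^2d\nu=N\langle\Delta w,w\rangle+\kappa+O(N^{-1}).
\]
This identity holds for any unit vector of $\cP\otimes K$. For
$D^{-1/2}\Pi$, which is annihilated by $\Delta$, the left side tends to $n$
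by (Q2) and (Q3). Thus $\kappa=n$.

Apply Lemma \ref{fock} to $w(\cdot,y)$ and integrate in $y$. By Step 3,
$\int\|(1-P_y)w(\cdot,y)\|^2d\mu(y)\to0$. The same holds in the other
variable. With $b(y)=\sqrt D\,w(y,y)/\Pi(y,y)\in K$, these statements read
\begin{equation}\label{mult}
w(x,y)\approx D^{-1/2}\Pi(x,y)\,b(y)\approx D^{-1/2}b(x)\,\Pi(x,y).
\end{equation}
Therefore $\|b\|_{L^2}\to1$. Since $\tr w=0$, we also have
$\int b\,d\mu\to0$.

Let $p_g(x,y)=|U_g(x,y)|^2/D$ and $\sigma_g=\sigma(U_g)$. Relation
(\ref{inv}) says that $U_g(\sigma_gw)\approx wU_g$. By (\ref{mult}),
\begin{equation}\label{pg}
\iint|\sigma_gb(y)-b(x)|^2p_g(x,y)\,d\mu(x)d\mu(y)\to0 .
\end{equation}
We have $\int p_g(x,y)d\mu(x)=\Pi(y,y)/D\to1$. By (Q3) there is $R$ such
that, for each $y$, half of this mass lies in the ball
$\sqrt Nd(x,gy)\le R$. On this ball $p_g(x,y)\le Cp_{\rm id}(x,gy)$, by (Q2)
and (Q3). Integrate the inequality
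\[
|\sigma_gb(y)-b(gy)|^2\le2|\sigma_gb(y)-b(x)|^2+2|b(x)-b(gy)|^2
\]
against $p_g$ over these balls, and use (\ref{pg}) for $g$ and for the empty
word. We get $\|\sigma_gb-b\circ g\|_{L^2}\to0$, which contradicts Lemma
\ref{state}. Q.E.D.

\subsection{Energy estimate.}

Let $\Lambda=\Delta+N^{-1}$. The next statement is a quantum counterpart of
the bound on the $p$-energy in \cite{DKK}.

\begin{proposition}\label{energy}
There are positive $\gamma_0$, $p\le\frac14$, and $C$ such that for all
large $N$, all $K$, and every eigenvector $v\in\cP_0\otimes K$ of $\cL$ with
eigenvalue $\lambda\le\gamma_0$ we have $\|\Lambda^{-p}v\|\le C\|v\|$.
\end{proposition}

{\it Proof:} Let $h=\{f_a,u_j\}$. Extend $h$ to $\R^m$ and integrate its
gradient along segments. This gives
\[
h(x)-h(y)=\sum_lc_l(x,y)(u_l(x)-u_l(y)),\qquad
\|c_l\|_{C^k}\le C\|f_a\|_{C^{k+2}}.
\]
By (Q1),
$[X_a,Z_{u_j}]=-\sum_l\bT_{c_l}Z_{u_l}+O(\|f_a\|_{C^{k+2}}/N)$. It follows
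that
\[
[X_a,\Lambda]=\Lambda^{1/2}R_a\Lambda^{1/2},\qquad
\|R_a\|\le C\|f_a\|_{C^{k+2}}.
\]
For $0\le q\le\frac14$ the derivative of $\Lambda^{-q}X_a\Lambda^q$ in $q$ is
\[
\Lambda^{-q}[X_a,\log\Lambda]\Lambda^q=\int_0^\infty
\frac{s^q\Lambda^{1/2-q}}{\Lambda+s}\,R_a\,
\frac{s^{-q}\Lambda^{1/2+q}}{\Lambda+s}\,ds .
\]
Its norm is at most $2\|R_a\|$ by the Cauchy--Schwarz inequality, because
\[
\int_0^\infty\frac{s^{\pm2q}\Lambda^{1\mp2q}}{(\Lambda+s)^2}\,ds=
\int_0^\infty\frac{s^{\pm2q}}{(1+s)^2}\,ds\le2 .
\]
So $\Lambda^{-p}X_a\Lambda^p=X_a+B_a$, where $\sum\|B_a\|^2\le Cp^2$ by (A).
The vector $w=\Lambda^{-p}v$ satisfies $-\sum(X_a+B_a)^2w=\lambda w$.
Therefore
\[
\lambda\|w\|^2=\sum_a{\rm Re}\,\langle(X_a+B_a)w,(X_a-B_a^*)w\rangle
\ge\tfrac12\cE(w)-3Cp^2\|w\|^2 .
\]
If $\gamma_0$ and $p$ are small, then $C_1\cE(w)\le\frac12\|w\|^2$. By
Proposition \ref{hardy},
$\|w\|^2\le2C_1\langle\Delta\Lambda^{-2p}v,v\rangle$, and the operator
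$\Delta\Lambda^{-2p}$ is uniformly bounded. Q.E.D.

\section{The multipoint motion.}\label{multi}

We need two auxiliary objects, which also appear in the next section. The
first is the Casimir operator $\cC=\sum_\alpha\dot\rho(E_\alpha)^2$, where
the $E_\alpha$ form an orthonormal basis of Hermitian matrices. A nontrivial
irreducible representation of $PU(H)$ has an integer highest weight
$\lambda_1\ge\dots\ge\lambda_D$ with zero sum and
$\lambda_1-\lambda_D\ge2$. On it $\cC$ is the scalar
\begin{equation}\label{cas}
\cC=\sum_i\lambda_i^2+\sum_{i<j}(\lambda_i-\lambda_j)
\ge2+(D-1)(\lambda_1-\lambda_D)\ge2D .
\end{equation}
The second is a partition of unity at scale $r$. It consists of
$O(r^{-2n})$ smooth functions $\chi_\beta\ge0$ with $\sum\chi_\beta^2=1$ and
$\|\chi_\beta\|_{C^j}\le C_jr^{-j}$. Each support has diameter at most $r$
and meets a bounded number of the others.

{\it Proof of Theorem \ref{fixed}:} We show that $\gamma=\gamma_0/2$ works.
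Otherwise, for some $t$ and a sequence $N\to\infty$, the operator $\cL$ of
$\rho_t$ has unit eigenvectors $v$ which are orthogonal to the invariant
vectors and have eigenvalues at most $\gamma_0$. Extend the previous notation
by $Z_h=\dot\rho_t(T_h)$, so that $\|Z_h\|\le2t\sup|h|$.

First we prove that
\begin{equation}\label{neutral}
Z_hv\to0\quad\text{for all }h\in C^\infty(M).
\end{equation}
The real functions with this property form a closed subspace. It contains
the constants, for which $Z_h=0$. It contains the $f_a$, because
$\|Z_{f_a}v\|=\|X_av\|/N$. Suppose it contains $h$, and let $h'=\{f_a,h\}$.
By (Q1), $Z_{h'}=[Z_h,X_a]+o(1)$. Hence
\[
\|Z_{h'}v\|^2=\langle X_av,Z_hZ_{h'}v\rangle+
\langle Z_hv,X_aZ_{h'}v\rangle+o(1).
\]
Again by (Q1), the vectors $X_av$ and $X_aZ_{h'}v$ are bounded, and
$Z_hZ_{h'}v=Z_{h'}Z_hv+o(1)$ tends to zero. So the subspace contains $h'$.
Now (\ref{neutral}) follows from (B).

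Let $P_{ij}$ be the projection onto the invariant vector in the product of
the $i$-th factor $H$ and the $j$-th factor $\bar H$. We have
$\sum E_\alpha^2=D$. The operator $\sum E_\alpha\otimes E_\alpha$ is the
transposition of the factors, and $\sum E_\alpha\otimes\bar E_\alpha$ is $D$
times the projection onto the invariant vector. So
$\cC\le2tD+2t^2-2D\sum P_{ij}$, and by (\ref{cas})
\begin{equation}\label{unpaired}
t-\sum_{i,j}\|P_{ij}v\|^2\ge1-t^2/D .
\end{equation}

Fix $r$ and let $F(x,y)=\sum\chi_\beta(x)\chi_\beta(y)$. Then $0\le F\le1$,
and $F$ vanishes for $d(x,y)>r$. Expand $\sum Z_{\chi_\beta}^2$. The terms
involving a single factor add up to $2t+o(1)$, by (Q1). The cross terms of
two like factors are nonnegative, because $T_{\chi_\beta}\ge0$. Thus
\begin{equation}\label{expand}
\sum_\beta\|Z_{\chi_\beta}v\|^2\ge
2t-2\sum_{i,j}\langle\bT_F^{(ij)}v,v\rangle-o(1).
\end{equation}
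By (Q1) and (\ref{Delta}), $\|\Lambda\bT_F\|\le Cr^2$ for large $N$. By
H\"older's inequality in the spectral representation of $\Lambda$,
$\|\Lambda^p\bT_F\|\le Cr^{2p}$. The projection $P_{ij}$ commutes with
$\rho_t$. So Proposition \ref{energy} applies to $(1-P_{ij})v$, with $K$ the
product of the other factors. It gives
$\|\bT_F^{(ij)}(1-P_{ij})v\|\le Cr^{2p}$, whence
\[
\langle\bT_F^{(ij)}v,v\rangle\le\|P_{ij}v\|^2+Cr^{2p}.
\]
By (\ref{unpaired}), the right side of (\ref{expand}) is at least
$2-Ct^2r^{2p}-o(1)$. For small $r$ this contradicts (\ref{neutral}). Q.E.D.

\section{Arbitrary representations.}\label{all}

\subsection{Moment estimates.}

Let $\rho$ be a nontrivial irreducible representation of $PU(H)$, with
Casimir eigenvalue $\cC$. Constants in this section do not depend on $\rho$.
We write $\tau$ for the normalized trace, on $H$ or on the space of $\rho$.
Given finitely many traceless Hermitian operators $A_\beta$ on $H$, put
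\[
Q=\sum_\beta\dot\rho(A_\beta)^2,\qquad S=\sum_\beta A_\beta^2,
\]
\[
\eta=\tau\big((S-\tau(S))^2\big)+\sum_{\beta,\beta'}\tau(A_\beta A_{\beta'})^2 .
\]

\begin{lemma}\label{var}
We have $\tau(Q)\ge\tau(S)\,\cC/D$ and
$\tau\big((Q-\tau(Q))^2\big)\le C\eta\,(\cC/D)^2$.
\end{lemma}

{\it Proof:} By Schur's lemma
$\tau(\dot\rho(A)^2)=\cC\tr(A^2)/(D^2-1)$ for traceless $A$. This gives the
first claim.

For $D\ge4$ the symmetric square of $\cP_0$ is the sum of four inequivalent
irreducible representations. They are the trivial one, the adjoint one, and
two of dimensions $D^2(D\mp1)(D\pm3)/4$. Consider the equivariant map
$\Phi(A\otimes B)=\dot\rho(A)\dot\rho(B)$, with the norm $\tau(Y^*Y)^{1/2}$ on
the target. The images of the four components are orthogonal. On a component
$W$ the map $\Phi$ is $c_W$ times an isometry, and
\[
c_W^2\dim W\le\sum_{\alpha,\alpha'}
\tau\big(\dot\rho(E_{\alpha'})\dot\rho(E_\alpha)^2\dot\rho(E_{\alpha'})\big)
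=\cC^2 .
\]
Now $Q=\Phi({\bf q})$, where ${\bf q}=\sum A_\beta\otimes A_\beta$, and the
trivial component is mapped to $\tau(Q)$. Therefore
\[
\tau\big((Q-\tau(Q))^2\big)\le
\cC^2\sum_{W\ {\rm nontrivial}}\|{\bf q}_W\|^2/\dim W .
\]
For the two large components we use
$\|{\bf q}\|^2=D^2\sum\tau(A_\beta A_{\beta'})^2\le D^2\eta$. For the adjoint
one, consider the map sending $A\otimes B$ to the traceless part of $AB$. On
the symmetric square it vanishes on the other three components. On the
adjoint component it multiplies squared norms by $(D^2-4)/2D$, which is the
usual identity for the symmetric structure constants of $su(D)$. It sends
${\bf q}$ to $S-\tau(S)$. So the adjoint component of ${\bf q}$ has squared
norm at most $2D^2\eta/(D^2-4)$. Q.E.D.

For a unit vector $v$, let $m_s$ be the spectral measure of $Q/\tau(Q)$ in
the state $\rho(U_s)v$, averaged over the noise. It is a probability measure
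on $[0,\infty)$.

\begin{lemma}\label{transfer}
Suppose that $\tau(S)$ is bounded away from zero and $\eta$ is bounded. There
is $C_2$ such that for $s=C_2\log N$, uniformly in $\rho$ and $v$,
\[
\int x\,dm_s=1+O(N^{-1}),\qquad \int(x-1)^2dm_s\le C(\eta+N^{-1}).
\]
\end{lemma}

{\it Proof:} We have $\rho(U)^*\dot\rho(A)\rho(U)=\dot\rho(U^*AU)$. So for
$j=1,2$ the operator $\rho(U)^*Q^j\rho(U)$ is obtained from
$(\Ad U^*)^{\otimes2j}{\bf q}^{\otimes j}$ by applying $\dot\rho$ to each
factor and multiplying. Since $\|\dot\rho(E_\alpha)\|^2\le\cC$, the last
operation has norm at most $D^{2j}\cC^j$. The Haar average of
$\rho(U)^*Q^j\rho(U)$ is the scalar $\tau(Q^j)$. The representation
$\Ad^{\otimes2j}$ is $\rho_{2j}$, so Theorem \ref{fixed} yields
\[
\big\|\E\,\rho(U_s)^*Q^j\rho(U_s)-\tau(Q^j)\big\|
\le D^{2j}\cC^j\|{\bf q}\|^je^{-\gamma s}
\le CD^{4j}e^{-\gamma s}\tau(Q)^j .
\]
Choose $C_2$ so that $D^8e^{-\gamma s}\le N^{-1}$, and apply Lemma
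\ref{var}. Q.E.D.

\subsection{Proof of the Main Result.}

{\it Proof of Theorem \ref{main}:} It suffices to treat irreducible $\rho$.
Let $v$ be a unit eigenvector of $\cL$ with eigenvalue $\lambda$. We may
assume that $\lambda\le1$. Let $s=C_2\log N$, and let $P$ be the spectral
projection of $Q$ onto $[0,\tau(Q)/2]$. By (\ref{cas}) and Lemma \ref{var},
\begin{equation}\label{cheb}
\|(1-P)v\|^2\le2\langle Qv,v\rangle/\tau(Q)\le\langle Qv,v\rangle/\tau(S).
\end{equation}
Note that $\dot\rho$ vanishes on scalars, and that
$\E\rho(U_s)v=e^{-\lambda s/2}v$.

First assume only (A) and (B). Take a single operator
$A=T_{f_a}-\tau(T_{f_a})$, where $f_a$ is nonconstant. Then $\eta$ is
bounded, and $\tau(S)$ tends to the variance of $f_a$. Since
$\langle Qv,v\rangle\le\lambda/N^2$, we have $\|(1-P)v\|\le C/N$. By Lemma
\ref{transfer} and the Paley--Zygmund inequality,
$\E\|(1-P)\rho(U_s)v\|^2\ge c_1>0$. On the other hand,
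\[
\E\|\rho(U_s)v-v\|^2=2(1-e^{-\lambda s/2})\le\lambda s .
\]
Thus $\sqrt{c_1}\le C/N+\sqrt{\lambda s}$, and $\lambda\ge c/\log N$.

Now assume (C). Take the partition of unity at scale $r=N^{-\delta}$, where
$\delta>0$ is so small that $r^{-4n-2k-2\ell}\le N$. Let
$A_\beta=T_{\chi_\beta}-\tau(T_{\chi_\beta})$. We have
$\tau(T_{\chi_\beta})=O(r^{2n})$, and by (Q1)
\[
T_{\chi_\beta}T_{\chi_{\beta'}}=T_{\chi_\beta\chi_{\beta'}}+O(r^{4n}).
\]
Hence $S=1+O(r^{2n})$. Moreover, $\tau(A_\beta A_{\beta'})$ is $O(r^{2n})$ if
the two supports meet, and $O(r^{4n})$ otherwise. So $\eta\le Cr^{2n}$. By
(C) and the Cauchy--Schwarz inequality,
\[
\langle Qv,v\rangle=\sum_\beta\|\dot\rho(T_{\chi_\beta})v\|^2
\le Cr^{-2n-2\ell}\lambda/N^2\le C/N .
\]
So $\|Pv\|\ge\frac12$ by (\ref{cheb}). Chebyshev's inequality and Lemma
\ref{transfer} give
\[
\tfrac12e^{-\lambda s/2}\le\|P\,\E\rho(U_s)v\|
\le\big(\E\|P\rho(U_s)v\|^2\big)^{1/2}\le Cr^n=CN^{-n\delta}.
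\]
Since $s=C_2\log N$, this implies $\lambda\ge n\delta/C_2$ for large $N$.
Q.E.D.

\section{Random waves and eigenvalues.}\label{conseq}

In this section $f_0$ is again arbitrary.

{\it Proof of Theorem \ref{wave}:} Fix $z_1,\dots,z_l,z_1',\dots,z_l'\in\C^n$
and let
\[
J(\psi)=\int_M\prod_{i=1}^l\psi_y(z_i)\overline{\psi_y(z_i')}\,d\mu(y).
\]
Let $\zeta$ be the isotropic complex Gaussian vector in $H$ with
$\E\|\zeta\|^2=1$. Its covariance kernel is $\Pi/D$. By (Q2), the number
$J_N=\E J(\zeta)$ tends to the corresponding moment of the Bargmann--Fock
field.

By Wick's formula, $\E|J(\zeta)-J_N|^4$ is a sum of integrals over
$y_1,\dots,y_4$ of products of bounded covariances, in which each $y_i$ is
linked to some other $y_j$. The graph of links contains a forest with two
edges. By (Q3) each of these edges contributes a factor $O(N^{-n})$, so the
expectation is $O(N^{-2n})$. Write $\zeta=\|\zeta\|\phi$, where $\phi$ is
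uniform on the unit sphere and independent of $\|\zeta\|$. Then
$J(\zeta)=\|\zeta\|^{2l}J(\phi)$ and $\E(\|\zeta\|^{2l}-1)^4=O(D^{-2})$.
Therefore $\E|J(\phi)-J_N|^4=O(N^{-2n})$.

The functional $\psi\mapsto\psi_y(z)$ has norm $O(\sqrt D)$. So
$|J(U\psi^N)-J_N|^4$ is a sum of matrix coefficients of the $\rho_t(U)$,
$t\le4l$, between vectors of norm $O(N^C)$. By Theorem \ref{fixed},
\[
\E|J(U_{s_N}\psi^N)-J_N|^4\le CN^{-2n}+N^Ce^{-\gamma s_N}.
\]
The right side is summable in $N$. By the Borel--Cantelli Lemma, almost
surely $J(U_{s_N}\psi^N)-J_N\to0$ for all $l$ and all rational points. The
remaining moments of the local law vanish because of the uniform phase. A
Gaussian law is determined by its moments, so the finite dimensional
distributions at rational points converge. Finally,
\[
\int_M\int_{|z|\le R}|\psi_y(z)|^2dz\,d\mu(y)\le C_R\|\psi\|^2 ,
\]
so the local laws are tight by Montel's theorem. Q.E.D.

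{\it Proof of Theorem \ref{CUE}:} Give $PU(H)$ the bi-invariant distance
$\min_\theta\|e^{i\theta}U-V\|$. The map $A\mapsto e^{iA}$ from the Hermitian
operators of norm at most $\pi$ is onto and $1$-Lipschitz. So the ball
$B_\delta$ around the identity has Haar measure at least $(c\delta)^{D^2}$.
Let $F$ be a $1$-Lipschitz function with zero mean, and let
$F_s(V)=\E F(U_sV)$. Then $F_s$ is $1$-Lipschitz, and
$\|F_s\|_{L^2}\le2e^{-\gamma_Ns}$ by Theorem \ref{main}. Averaging over
$B_\delta$ we get
\[
|\E F(U_s)|\le\delta+2e^{-\gamma_Ns}(c\delta)^{-D^2/2}.
\]
Take $\delta=N^{-j}/2$. For $s$ as in the Theorem the right side is at most
$N^{-j}$, and the coupling exists by Kantorovich duality. Q.E.D.

\end{document}
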